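# Proper learning of arbitrary Gaussian mixtures with nearly optimal robustness

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every fixed $k$ we give a polynomial-time algorithm that learns any mixture of $k$ nonsingular Gaussians in $\mathbb R^d$ from an $\varepsilon$-corrupted sample. It outputs a mixture of $k$ Gaussians with total variation error $\varepsilon\,\mathrm{polylog}(1/\varepsilon)$. No bound on weights, separation or condition numbers is needed. Under the assumptions of Liu and Moitra's parameter-learning theorem, the error in each weight and component drops from $\varepsilon^{c_k}$ to $O(\varepsilon\log^{2k-1}(1/\varepsilon))$. We also show that efficient statistical query algorithms must incur density error $\Omega(\varepsilon\log^k(1/\varepsilon))$.

## 1. Introduction

Let $M=\sum_{i\le k}w_iG_i$, where $G_i=\mathcal N(\mu_i,\Sigma_i)$ on $\mathbb R^d$ and $\Sigma_i\succ0$. In an *$\varepsilon$-corrupted sample*, an adversary inspects $n$ independent draws from $M$ and replaces up to $\varepsilon n$ of them. Throughout, $k$ is fixed and $L=\log(1/\varepsilon)$.

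### Previous results

To my knowledge, the best polynomial-time guarantees are the following. Here $c_k>0$ denotes a small constant.

| Work | Output | Error | Assumptions |
|---|---|---|---|
| Liu–Moitra [LM21] | parameters | $\varepsilon^{c_k}$ | weights $\Omega(1)$; separation $\Omega(1)$, later $\varepsilon^{c_k}$; variances in $(d/\varepsilon)^{\pm O(1)}$ |
| Bakshi et al. [B+22] | $k$ Gaussians; parameters if weights and separation exceed $\varepsilon^{c_k}$ | $\varepsilon^{c_k}$ | none |
| Liu–Moitra [LM22] | improper: polynomials times Gaussians | $\varepsilon L^{O_k(1)}$ | weights $\Omega(1)$; variances in $L^{\pm O(1)}$ |

The work [D+23] removes sum-of-squares from [B+22]. Error $O(\varepsilon L)$ is known for $k=1$ [D+19]. Error $O(\varepsilon)$ is known for $d=1$ [LS17], and in exponential time [A+20]. For uncorrupted mixtures with identity covariances and bounded means, He and Cheng [HC26] recently obtained the optimal proper rate in polynomial time.

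### New results

**Theorem 1.** For every $k$ there are constants $\varepsilon_k,\gamma_k,C_k>0$ and an algorithm with the following guarantee. Let $\varepsilon\le\varepsilon_k$ and $n\ge(2d)^{Ck}\varepsilon^{-4}$, with $C$ absolute. Given $\varepsilon$ and an $\varepsilon$-corrupted sample of size $n$ from any $M$, the algorithm runs in time $n^{C}\varepsilon^{-C_k}$. With probability $0.99$ it outputs a mixture $\widehat M=\sum\hat w_i\widehat G_i$ of at most $k$ Gaussians with
$$\mathrm{TV}(M,\widehat M)\le C_k(\varepsilon+w_{\rm light})L^{2k-1},\qquad w_{\rm light}=\sum_{i:\,w_i<\varepsilon L^{\gamma_k}}w_i .$$

So the error is always $\varepsilon L^{O_k(1)}$. It is $O_k(\varepsilon L^{2k-1})$ if every weight is at least $\varepsilon L^{\gamma_k}$.

**Theorem 2.** Suppose also that, for some $0<b\le\frac12$, we have $\mathrm{TV}(G_i,G_j)\ge b$ for $i\ne j$ and $w_i\ge b^{-\gamma_k}\varepsilon L^{\gamma_k}$ for all $i$. Then, after relabelling, the same output satisfies
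$$|w_i-\hat w_i|+w_i\,\mathrm{TV}(G_i,\widehat G_i)\le C_k\,b^{-\gamma_k}\,\varepsilon L^{2k-1}\qquad\text{for all }i.$$

**Theorem 3.** For all $k,m$ there is $c>0$ such that the following holds for small $\varepsilon$ and large $d$. Consider a statistical query (SQ) algorithm with access to an arbitrary distribution within distance $\varepsilon$ of a mixture $M$ whose weights are $\Omega_k(1)$. If it learns $M$ to error $c\,\varepsilon L^k$, then it makes $2^{d^{\Omega(1)}}$ queries or uses tolerance $d^{-\Omega(m)}$.

Theorem 1 attains the accuracy of [LM22] with a proper output and without its weight and variance bounds. Theorem 2 improves the exponent of $\varepsilon$ in the main theorem of [LM21] to $1$, which is optimal. Theorem 3 is evidence that the power of $L$ must grow linearly in $k$.

Time is counted in real arithmetic, with exponentials, spectral decompositions and Gaussian sampling as primitives. Unlike [B+22], I do not treat bit complexity or singular covariances. The constant $\gamma_k$ is not optimized, and the gap between $L^k$ and $L^{2k-1}$ remains open.

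### Method and credit

The algorithm repeatedly halves the error of a hypothesis. It first locates every component that matters at the current error level (Section 6). It then re-estimates and refits the moments of each group of nearby components (Section 7). The main new tools are constant-factor proper moment fitting with unknown covariances (Section 3), two dimension-free inequalities (Section 4), and Gaussian windows that zoom in on thin components of small weight.

Several ideas are borrowed:

- Hermite moments and annihilating differential operators come from [Kan21, LM21, LM22].
- Filtering against the moments of a current estimate comes from [D+19, LM22].
- Recovering covariances up to low-rank terms by random contractions, and cutting along thin directions, come from [B+22].
- Theorem 4 and Lemma 7 have analogues for identity covariances in [HC26] and [DWYZ23]. A version of Lemma 7 with logarithmic losses is in [LM22].

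## 2. Preliminaries

Constants, including those in $O,\Omega,\lesssim,\asymp$, depend only on $k$, and $\varepsilon$ is small in terms of $k$. Put $D=4k-2$.

We identify measures with densities, write $\nu(\varphi)=\int\varphi\,d\nu$, and let $\|\nu\|_1$ be the total mass of $|\nu|$. For a Gaussian $\Gamma$ put $\|p\|_\Gamma=\Gamma(p^2)^{1/2}$. A *quadratic* is a polynomial of degree at most 2. A *$k$-mixture* has at most $k$ components and total weight at most 1.

We use three standard facts.

**(F1)** Let $p$ be a polynomial of degree at most $j$ in a Gaussian vector, possibly vector-valued. For $q\ge2$ and $t>0$,
$$\|p\|_{L^q}\le q^{j/2}\|p\|_{L^2},\qquad \Pr\big[|p|\le t\|p\|_{L^2}\big]\le C_jt^{1/j}.$$
These are hypercontractivity and the Carbery–Wright inequality [CW01]. The first gives $\Pr[|p|>eL^{j/2}\|p\|_{L^2}]\le\varepsilon$.

**(F2)** $\mathrm{TV}(\mathcal N(\mu,I+A),\mathcal N(0,I))\asymp\min(1,|\mu|+\|A\|_F)$; see [AAL23].

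**(F3)** A nonzero linear combination of $m$ univariate Gaussians with distinct variances has at most $2m-2$ zeros [KMV10].

### The Hermite generating function

Fix a Gaussian $\Gamma$ and use *$\Gamma$-coordinates*, in which $\Gamma=\mathcal N(0,I)$. The *radius* of $G=\mathcal N(\mu,I+A)$, or of the pair $(\mu,A)$, is $r_\Gamma(G)=\max(|\mu|,\|A\|_F^{1/2})$. For a signed combination $f$ of Gaussians define
$$F_f(X)=\int e^{X\cdot x-X\cdot X/2}f(dx)=\sum_\alpha f(\mathrm{He}_\alpha)\frac{X^\alpha}{\alpha!}.$$
Then $F_G=\exp(\mu\cdot X+\frac12X^\top AX)$. We write $F^{\le j}$ and $F^{>j}$ for the parts of degree at most $j$ and above $j$. The *dilation* $X\mapsto sX$ multiplies radii by $s$ and the degree-$j$ part by $s^j$.

Let $g$ be a standard complex Gaussian vector in $\mathbb C^d$, and put $\|F\|^2=\mathbb E|F(g)|^2$. Monomials are orthogonal, with $\|X^\alpha\|^2=\alpha!$. Hence
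$$\|F_f^{\le j}\|=\sup\{f(p):\deg p\le j,\ \|p\|_\Gamma\le1\},\qquad \|F_f\|=\|f/\Gamma\|_\Gamma, \tag{1}$$
the latter when all radii are below 1. Polynomials of bounded degree satisfy $\|PQ\|\lesssim\|P\|\|Q\|$ and $\mathbb E\big(|\nabla P(g)|^2+\|\nabla^2P(g)\|_F^2\big)\lesssim\|P\|^2$.

### Domination

Applying (1) to $G(p^2)$ gives
$$\|p\|_G\lesssim(1+r_\Gamma(G))^D\|p\|_\Gamma\qquad(\deg p\le D). \tag{2}$$
Say that $\Gamma$ *$R$-dominates* $G$ if $\|p\|_G\le R\|p\|_\Gamma$ for all quadratics $p$. Testing with $(u\cdot x)^2$ and $x^\top Bx-\operatorname{tr}B$ shows that this implies
$$|\mu|^2+\|A\|_F\lesssim R. \tag{3}$$
Under $\mathcal N(\mu,\Sigma)$, the variance of $x^\top Bx+v\cdot x$ is $2\|\Sigma^{1/2}B\Sigma^{1/2}\|_F^2+|\Sigma^{1/2}(2B\mu+v)|^2$. Therefore
$$\|\ell\|_G\lesssim\|\ell\|_\Gamma\text{ for all affine }\ell\quad\Longrightarrow\quad\operatorname{Var}_Gp\lesssim\operatorname{Var}_\Gamma p\text{ for all quadratics }p. \tag{4}$$

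## 3. Proper moment fitting with constant-factor loss

**Theorem 4.** There is $C_0\ge1$ with the following property. Suppose we are given $k'\le k$, $R>0$, $\delta\in(0,1)$, and a real polynomial $\tilde h$ of degree at most $D$. Suppose $\|\tilde h-F_M^{\le D}\|\le\delta$ for some $k'$-mixture $M$ with radii at most $R$.

Then in time $\mathrm{poly}(d^D)(2/\delta)^{O(1)}$, with probability at least $1/4$, we can find weights $w_i'$ and pairs $(\mu_i',A_i')$ of radius at most $C_0R$, for $i\le k'$, such that
$$\Big\|\Big(\sum_iw_i'e^{\mu_i'\cdot X+X^\top A_i'X/2}\Big)^{\le D}-F_M^{\le D}\Big\|\lesssim\max(R,1/R)^D\delta .$$

Repeating and keeping the best fit to $\tilde h$ makes the failure probability exponentially small.

The moments need not determine the parameters to accuracy $O(\delta)$. We will instead move the parameters into a known space of bounded dimension while changing the moments by only $O(\delta)$. The first lemma controls such a move by its first-order effect.

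Let $\theta$ and $e$ be $m$-tuples of real polynomials in $X$, each of degree at most 2 and norm $O(1)$, with $m=O(1)$. Let $f$ range over real polynomials in $m$ variables with a fixed degree bound $O(1)$, and let $|f|$ be the coefficient norm. For $\tau\in(0,1]$ put
$$[f]=\|f\circ\theta\|+\tau|f|,\qquad \mathcal E(f)^2=\mathbb E_g\Big\|\sum_j(\partial_jf)(\theta(g))\,e_j\Big\|^2 .$$
Write $e=\sum_{r\le m}z_r\psi_r$, with orthonormal real polynomials $\psi_r$ and vectors $z_r\in\mathbb R^m$ of norm $O(1)$. Let $\partial_z^\alpha$ denote iterated derivatives in the directions $z_r$.

**Lemma 5.** Suppose $\mathcal E(f)\lesssim[f]$ for all $f$. Then for all $f$ and all $\alpha\neq0$, with constants independent of $\tau$,
$$[\partial_z^\alpha f]+\|f\circ(\theta-e)-f\circ\theta\|\ \lesssim\ \mathcal E(f)+\tau|f|\ \lesssim\ [f].$$

*Proof.* We have $\mathcal E(f)^2=\sum_r\|(\partial_{z_r}f)\circ\theta\|^2$. Hence $[\partial_{z_r}f]\lesssim\mathcal E(f)+\tau|f|\lesssim[f]$. Iterating bounds $[\partial_z^\alpha f]$. The remaining bound follows from the finite Taylor expansion $f\circ(\theta-e)=\sum_\alpha(-\psi)^\alpha\,((\partial_z^\alpha f)\circ\theta)/\alpha!$. ∎

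The second lemma combines barycentric spanners [AK08] with the standard leave-one-out argument.

**Lemma 6.** Let $T$ be a linear map from $\mathbb R^m$ to a Euclidean space. Let $\mathcal K(g)$ be a nonempty subset of that space, closed under real scalars and depending semialgebraically on $g$. Put $\nu_g(c)=\operatorname{dist}(Tc,\mathcal K(g))+\tau|c|$, and draw $g_1,\dots,g_{4m}$ independently.

With probability at least $1/2$ there is a linear map $T_0$, with range spanned by $m$ elements of $\bigcup_s\mathcal K(g_s)$, such that
$$\Pr_g\big[\,|Tc-T_0c|\le m^2\nu_g(c)\text{ for all }c\,\big]\ge\tfrac12 .$$
In particular $|Tc-T_0c|\le m^2(|Tc|+\tau|c|)$.

*Proof.* Each $B_s=\{\nu_{g_s}\le1\}$ is a compact neighbourhood of 0. A *spanner* for an index set $S$ is an $m$-tuple from $\bigcup_{s\in S}B_s$ of maximal absolute determinant. By Cramer's rule, the coordinates of any $c$ in this basis are at most $\min_{s\in S}\nu_{g_s}(c)$ in absolute value.

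Take a spanner $(c_j)$ for $\{1,\dots,4m\}$. Choose $T_0c_j\in\bigcup_s\mathcal K(g_s)$ within distance 1 of $Tc_j$. Then $|(T-T_0)c|\le m$ on $\bigcup_{s\le4m}B_s$.

Now draw $g=g_{4m+1}$. Call $s$ *essential* if no spanner for $\{1,\dots,4m+1\}$ lies in $\bigcup_{s'\ne s}B_{s'}$. At most $m$ indices are essential. By symmetry, the last one is essential with probability below $1/4$.

If it is not essential, expand $c$ in a spanner for $\{1,\dots,4m+1\}$ that lies in $\bigcup_{s\le4m}B_s$. This gives $|(T-T_0)c|\le m^2\nu_g(c)$. Markov's inequality finishes the proof. ∎

We also use the following consequence of (F1) and Markov's inequality. For a vector-valued polynomial $Q$ of bounded degree and any random variable $Z$,
$$\Pr[\,|Q(g)|\le Z\,]\ge\tfrac12\quad\Longrightarrow\quad\mathbb E|Q(g)|^2\lesssim\mathbb EZ^2. \tag{5}$$

*Proof of Theorem 4.* By dilation assume $R=1$. For notation take $k'=k$. Let $\theta$ list the $2k$ forms $\mu_i\cdot X$ and $X^\top A_iX$. Then $h:=F_M^{\le D}=p\circ\theta$ for a polynomial $p$ that depends only on the weights and has $|p|\lesssim1$.

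**Step 1: the matrices, up to bounded rank.** Put $Tc=\sum c_iA_i$. By the chain rule, for every $f$,
$$\nabla^2(f\circ\theta)(g)=2Tc+(\text{a complex symmetric matrix of rank}\le2k), \tag{6}$$
where $c\in\mathbb C^k$ lists the derivatives of $f$ at $\theta(g)$ in its quadratic arguments. Define
$$\mathcal K(g)=\operatorname{span}\{\operatorname{Re}\nabla^2\tilde h(g),\operatorname{Im}\nabla^2\tilde h(g)\}+\{\text{real symmetric matrices of rank}\le4k\}.$$
By (6), both $T\operatorname{Re}c$ and $T\operatorname{Im}c$ lie within $\|\nabla^2(f\circ\theta)(g)\|_F$ of $\mathcal K(g)$. When $f=p$, they also lie within $\|\nabla^2(h-\tilde h)(g)\|_F$ of it.

Apply Lemma 6 with $\tau=\delta$, and let $A_i^*$ be the image of the $i$th basis vector under $T_0$. Let $e$ be zero in the linear entries and $X^\top(A_i-A_i^*)X$ in the quadratic entries. By (5), $\mathcal E(f)\lesssim[f]$ for all $f$, and $\mathcal E(p)\lesssim\delta$. By Lemma 5, $h^*=p\circ(\theta-e)$ is within $O(\delta)$ of $\tilde h$.

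Let $V$ be the span of the real and imaginary parts of the sampled Hessians of $\tilde h$. This is a known space of dimension $O(1)$. Each $A_i^*$ has norm $O(1)$ and is an element of $V$ plus a matrix of rank $O(1)$. The two summands may be large, which Step 2 allows for.

**Step 2: the remaining vectors.** Let $\ell_1,\dots,\ell_a$, with $a=O(1)$, be vectors of norm at most 1 spanning the $\mu_i$ and the ranges of these low-rank matrices. Let $(V_s)$ be an orthonormal basis of $V$. Let $\theta^*$ list the forms $\ell_j\cdot X$ and $X^\top V_sX$.

Each $\mu_i\cdot X$ is linear in the $\ell_j\cdot X$. Each $X^\top A_i^*X$ is a quadratic form in the $\ell_j\cdot X$ plus a linear form in the $X^\top V_sX$. Call these $2k$ representing polynomials $\pi_1,\dots,\pi_{2k}$, and put $p^*=p\circ\pi$. Then $h^*=p^*\circ\theta^*$. Choose $\tau$ so small that $\tau|p^*|$ and all $\tau|\pi_i|$ are at most $\delta$. The algorithm does not use $\tau$.

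Now put $Tc=\sum c_j\ell_j$. Let $\mathcal K(g)$ be the span of the real and imaginary parts of $\nabla\tilde h(g)$ and all the $V_sg$. For every $f$,
$$\nabla(f\circ\theta^*)(g)\in Tc+\operatorname{span}_{\mathbb C}\{V_sg\},$$
where $c$ lists the derivatives of $f$ in its linear arguments. So $T\operatorname{Re}c$ and $T\operatorname{Im}c$ lie within $|\nabla(f\circ\theta^*)(g)|$ of $\mathcal K(g)$. When $f=p^*$, they also lie within $|\nabla(h^*-\tilde h)(g)|$ of it.

Apply Lemma 6 with fresh samples, followed by (5) and Lemma 5, as in Step 1. This replaces the $\ell_j$ by vectors in the known space $U=\sum_s\mathcal K(g_s)$, of dimension $O(1)$, and changes $h^*$ by $O(\delta)$. The new means lie in $U$ and the new matrices in $V+\operatorname{Sym}^2U$. Their norms are $O(1)$, by Lemma 5 applied to the $\pi_i$.

**Step 3: search.** An $O(\delta)$-accurate solution therefore lies in a bounded ball of a known space of dimension $O(1)$. The moments are $O(1)$-Lipschitz on this ball. Search a $\delta$-net of the ball and of the weights, and return the best fit to $\tilde h$. ∎

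## 4. Two dimension-free inequalities

**Lemma 7.** There is $\eta_0\in(0,\frac12)$ such that, if $f=\sum_{i\le2k}a_iG_i$ has real coefficients and radii at most $\eta\le\eta_0$, then
$$\|F_f^{>D}\|\lesssim\eta\,\|F_f^{\le D}\|.$$

*Proof.* Write $F=F_f$, with homogeneous parts $F_j$. Suppose $\|F\|\lesssim\|F^{\le j}\|$ holds for all radii below some constant. Then dilation gives $\|F^{>j}\|\lesssim\eta\|F^{\le j}\|$. We prove the former inequality first for $j=N:=2^{2k}-2$, and then for $j=D$.

**Degree $N$.** Fix $X\in\mathbb C^d$. Put $\alpha_i=\mu_i\cdot X$, $\beta_i=X^\top A_iX$, and $s=\max_i(|\alpha_i|+|\beta_i|)$. Consider
$$u(y)=F(yX)=\sum_i a_ie^{\alpha_iy+\beta_iy^2/2}.$$
The operator $\mathcal D_i=\partial_y-\alpha_i-\beta_iy$ lowers the degree of a polynomial prefactor of the $i$th exponential. It raises the degrees of the other prefactors by at most one. So $\mathcal D_{2k}^{2^{2k-1}}\cdots\mathcal D_2^2\mathcal D_1u=0$, as in [LM21].

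Let $u_0=u,u_1,\dots,u_{N+1}=0$ be the results of applying these factors one at a time. Then $|u_j'|\le s|u_j|+|u_{j+1}|$ on $[0,1]$. Also $|u_j(0)|\lesssim(1+s)^N\sum_{l\le N}|F_l(X)|$. Grönwall's inequality gives
$$|F(X)|\lesssim e^{2s}\sum_{l\le N}|F_l(X)|.$$
For $X=g$ and small radii, (F1) gives $\mathbb Ee^{8s}\lesssim1$. Cauchy–Schwarz and (F1) now yield $\|F\|\lesssim\|F^{\le N}\|$.

It remains to show that $\|F^{\le N}\|\lesssim\|F^{\le D}\|$ for small radii.

**Dimension one.** By continuity assume that the variances are distinct. By (F3) there is a polynomial $p$ of degree at most $D$ with $\|p\|_\Gamma=1$ and $pf\ge0$. Write $f/\Gamma=P+E$, where $P$ is the Hermite projection to degree at most $N$. We have shown that $\|E\|_\Gamma\lesssim\eta\|P\|_\Gamma$. By (1) and (F1),
$$\|F^{\le D}\|\ge f(p)=\Gamma(|p|\,|P+E|)\ge(c-C\eta)\|F^{\le N}\|.$$
Let $c_j(\xi)$ be the coefficient of $y^j$ in $\sum a_i\exp(\xi_iy+\xi_{2k+i}y^2/2)$. We have proved that, for real $\xi$ in a fixed neighbourhood of 0,
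$$\max_{j\le N}|c_j(\xi)|\lesssim\max_{j\le D}|c_j(\xi)|. \tag{7}$$

**Any dimension.** Let $\theta$ list the $4k$ forms $\mu_i\cdot X$ and $X^\top A_iX$, so that $F_j=c_j\circ\theta$. Repeat Step 1 of Theorem 4 with small $\tau$, taking $\mathcal K$ to be the symmetric matrices of rank at most $8k$. This gives $e=\sum z_r\psi_r$ of norm $O(\eta+\tau)$ that satisfies the hypothesis of Lemma 5. Moreover, $\theta^0=\theta-e$ depends on only $O(1)$ orthonormal coordinates $x$.

For a polynomial $q$ of degree at most $N$, put
$$\Psi_q(x,t)=q\Big(\theta^0(x)+\sum_r t_rz_r\Big)=\sum_\alpha\frac{t^\alpha}{\alpha!}(\partial_z^\alpha q)(\theta^0(x)).$$
Then
$$\|q\circ\theta\|\ \lesssim\ \max_\alpha\|(\partial_z^\alpha q)\circ\theta^0\|\ \asymp\sup_{x,t\text{ real},\ |x|,|t|\le1}|\Psi_q(x,t)|\ \lesssim\ [q].$$
The first step is Taylor's formula. The second is equivalence of norms in bounded dimension. The last holds because Lemma 5 gives $\|(\partial_z^\alpha q)\circ\theta^0\|\lesssim[\partial_z^\alpha q]\lesssim[q]$.

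The points $\theta^0(x)+\sum t_rz_r$ are real and of size $O(\eta+\tau)$, so (7) applies to them. Hence $\max_{j\le N}\|F_j\|\lesssim\max_{j\le D}[c_j]$. Let $\tau\to0$. ∎

The next lemma is an inequality of Turán–Nazarov type. It needs no upper bound on the distances between the Gaussians.

**Lemma 8.** There is $C_1\ge1$ with the following property. Let $0<b\le\frac12$, and let $G_1,\dots,G_m$, with $m\le2k$, satisfy $\mathrm{TV}(\Gamma,G_i)\ge b$. Then all polynomials $P,P_i$ of degree at most $D$ satisfy
$$\Big\|P\Gamma+\sum_iP_iG_i\Big\|_1\ge b^{C_1}\|P\|_\Gamma .$$

*Proof.* Let $\Delta$ be any number exceeding the left side. In $\Gamma$-coordinates write $G_i=e^{q_i}\Gamma$. By (F2),
$$\operatorname{Var}_\Gamma q_i=\tfrac12\|\Sigma_i^{-1}-I\|_F^2+|\Sigma_i^{-1}\mu_i|^2\gtrsim b^2.$$

**Restriction to a circle.** Draw $x,y$ independently from $\Gamma$, and restrict all functions to $x\cos t+y\sin t$. Each point of this curve has law $\Gamma$. The functions $P,P_i,q_i$ become trigonometric polynomials of bounded degree. Write $|\cdot|_\circ$ for the $L^2$ norm on the circle, and put $u=P+\sum P_ie^{q_i}$.

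Apply (F1) to $P(x)$ and to $q_i(x)-q_i(y)$, and Markov's inequality to $\int|u|$. We can then fix $x,y$ with
$$|P|_\circ\gtrsim\|P\|_\Gamma,\qquad|q_i'|_\circ\gtrsim b\ \text{ for all }i,\qquad\int|u|\,dt\lesssim\Delta .$$

**An annihilating operator.** For an integer $j$, consider
$$\mathcal D_{i,j}=\frac{\partial_t-q_i'-\sqrt{-1}\,j}{1+|q_i'|_\circ}.$$
It deletes frequency $j$ from the prefactor of $e^{q_i}$, and raises the degrees of other prefactors by at most 2. So a product $\mathcal D$ of $O(1)$ such factors, with $|j|=O(1)$, kills every $P_ie^{q_i}$. Thus $\mathcal Du=\mathcal DP$. The coefficients of $\mathcal D$ are $O(1)$.

We claim that $|\mathcal D_{i,j}Q|_\circ\gtrsim b^{C}|Q|_\circ$ for complex trigonometric polynomials $Q$ of bounded degree. If $|q_i'|_\circ$ exceeds a large constant, the term $q_i'Q$ dominates and the claim holds.

Otherwise, take $|Q|_\circ=1$, so that $(q_i',Q)$ ranges over a compact semialgebraic set. On this set $\mathcal D_{i,j}Q=0$ forces $q_i'=0$, since multiplication by a nonzero real $q_i'$ of mean zero raises the top frequency of $Q$. The Łojasiewicz inequality [BCR98, §2.6] then gives $|\mathcal D_{i,j}Q|_\circ\gtrsim|q_i'|_\circ^C$. This proves the claim, and so
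$$|\mathcal DP|_\circ\gtrsim b^{O(1)}\|P\|_\Gamma .$$

**The upper bound.** For some $\sigma\asymp\Delta$ we have $|u|\le\sigma$ on nine tenths of the circle. Fix $j\ge1$ at most the order of $\mathcal D$. For any $K$, the set $\{|u|\le\sigma,\ |u^{(j)}|>K\sigma\}$ is a union of $O(1)$ intervals. Indeed, in the variable $\tan(t/2)$ all such sets belong to one family definable in the real exponential field. Such a family has a uniformly bounded number of connected components (Khovanskii; Wilkie [Wil96]).

On such an interval of length $\lambda$, a $j$th finite difference gives $K\sigma(\lambda/j)^j\le2^j\sigma$. Taking $K$ to be a large constant, we find that all these derivatives are $O(\Delta)$ on half of the circle. There $\mathcal DP=\mathcal Du=O(\Delta)$. Since $\mathcal DP$ has bounded degree, the Remez inequality gives $|\mathcal DP|_\circ\lesssim\Delta$. Combine the two bounds, and absorb constants using $b\le\frac12$. ∎

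This gives a short proof of robust identifiability. We will need its linear dependence on the weight.

**Corollary 9.** There is $C_2$ with the following property. Let $M,M'$ be $k$-mixtures, let $G$ be a component of $M$ of weight $w$, and let $0<\kappa\le\frac12$. If $\|M-M'\|_1<w\kappa^{C_2}$, then some component of $M'$ is within total variation distance $\kappa$ of $G$.

*Proof.* Suppose not. Put $b_0=\kappa$ and $b_{j+1}=b_j^{C_1}/4$. For some $j<k$, no component of $M$ has distance from $G$ in $[b_{j+1},b_j)$. Let $\bar w\ge w$ be the weight of those closer than $b_{j+1}$. Replacing them by $G$ changes $M$ by at most $\bar wb_j^{C_1}/2$. Lemma 8 with $\Gamma=G$ then gives $\|M-M'\|_1\ge\bar wb_j^{C_1}/2\ge w\kappa^{C_2}$. ∎

**Corollary 10.** There is $C_3$ with the following property. In Theorem 4, let $R\ge2$, and let $(\mu,A)$ be a component of $M$ of weight $w$. If $\delta\le wR^{-C_3}$, then some output pair satisfies $|\mu'-\mu|+\|A'-A\|_F\le R^{-10}$.

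*Proof.* Dilate $M$ and the output by $\eta_0/(C_0R)$. Both become genuine mixtures with radii at most $\eta_0$. By Lemma 7 and (1), their $L^1$ distance is $O(R^D\delta)$. Apply Corollary 9 with $\kappa=cR^{-12}$, use (F2), and undo the dilation. ∎

## 5. Filtering

A *test function* has the form
$$\varphi=\frac{\sum_{j\le2k}p_je^{q_j}}{\sum_{j\le2k}e^{\tilde q_j}},$$
where $\deg p_j\le D$ and the $q_j,\tilde q_j$ are quadratics. Put $J=2k(d+1)^D$ and $\xi=\varepsilon^2/J^3$.

Consider Boolean combinations of at most $4k$ sets $\{\varphi>t\}$. This class has VC dimension $J^{C}$ with $C$ absolute. Indeed, a class with $s$ real parameters, decided by $t$ arithmetic operations, comparisons and exponentials, has VC dimension $O(s^2t^2)$ [AB99, Theorem 8.14].

Give each sample point mass $1/n$. Let $M_i^{\rm emp}$ be the measure of the original points drawn from $G_i$. By the VC theorem, with probability $0.999$,
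$$|M_i^{\rm emp}(S)-w_iG_i(S)|\le\xi\qquad\text{for all }i\text{ and all such sets }S. \tag{8}$$
We assume (8) from now on. It is the only property of the original sample that we use, so the data may be reused adaptively.

For $I\subseteq[k]$ put $M_I=\sum_{i\in I}w_iG_i$. A subset $Y$ of the input is an *$\omega$-sample of $M_I$* if it differs by at most $\omega n$ insertions and deletions from the original points with labels in $I$. The input is a $2\varepsilon$-sample of $M$.

**Lemma 11.** Let $Y$ be an $\omega$-sample of $M_I$, with $\omega\ge\varepsilon$. Let $\Phi$ be a known Euclidean space of test functions of dimension at most $J$, and let $Q$ be a known quadratic form on $\Phi$. Suppose that all unit $\varphi\in\Phi$ satisfy
$$M_I(|\varphi|^L)\le B^L,\qquad|Q(\varphi)-M_I(\varphi^2)|\le\beta,\qquad\text{where }\beta\ge\omega B^2.$$
Given $\omega$ and $\beta$, we can compute in polynomial time a measure $Z\le Y$ such that, for all unit $\varphi$,
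$$(Y-Z)(1)\lesssim\omega,\qquad|Z(\varphi)-M_I(\varphi)|\lesssim\sqrt{\omega\beta},\qquad Z_{\rm bad}(\varphi^2)\lesssim\beta .$$
Here $Z_{\rm bad}$ is the part of $Z$ outside the original points with labels in $I$.

*Proof.* Fix an orthonormal basis of $\Phi$. Call an original point with label in $I$ *good* if every basis function is at most $B\sqrt{J/\varepsilon}$ in absolute value there. By Chebyshev's inequality and (8), this excludes mass at most $2\varepsilon$. On good points every unit $\varphi$ is bounded by $T=BJ/\sqrt\varepsilon$.

Let $\bar\varphi$ be $\varphi$ clipped to $[-T,T]$. Integrate (8) over level sets. The empirical and true integrals then agree within $O(\varepsilon B)$ for $\bar\varphi$, and within $O(\varepsilon B^2)$ for $\bar\varphi^2$ and $(\bar\varphi^2-e^2B^2)_+$. The moment bound gives $M_I(\varphi^21_{|\varphi|>eB})\le e^2B^2\varepsilon$. Consequently:

- (a) Any mass $O(\omega)$ of original points with labels in $I$ contributes $O(\omega B^2)$ to $\bar\varphi^2$ and $O(\omega B)$ to $|\bar\varphi|$.
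- (b) The good part of $Y$ integrates $\varphi$ to $M_I(\varphi)+O(\omega B)$, and $\varphi^2$ to $Q(\varphi)+O(\beta)$. The rest of $Y$ has mass at most $3\omega$.

Start with $Z=Y$, and let $C'$ be a large constant. Repeat the following while some unit $\varphi$ has $Z(\varphi^2)>Q(\varphi)+C'\beta$. Order the support of $Z$ by decreasing $\varphi^2$. Let $S$ be the shortest initial segment of mass at least $3\omega$, or the whole support if there is none. Multiply the weights on $S$ by $1-\varphi^2/\max_S\varphi^2$.

By (b), the points that are not good contribute at least $C'\beta/2$ to $Z(\varphi^2)$. Hence so does $S$. By (a), the good points of $S$ contribute only $O(\beta)$. So each step removes less good mass than other mass, and it deletes at least one point.

At termination, at most $3\omega$ of good mass is lost. By (a) and (b), the remaining good points contribute at least $Q(\varphi)-O(\beta)$ to $Z(\varphi^2)$. The other points therefore contribute $O(\beta)$. By Cauchy–Schwarz, they contribute $O(\sqrt{\omega\beta})$ to $Z(\varphi)$. ∎

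We will take $Q(\varphi)=H(\varphi^2)$ for a known mixture $H$. Suppose $H$ obeys the same moment bound and $\|M_I-H\|_1\le\delta$, with $\delta\ge\varepsilon$. Then Hölder's inequality gives
$$|H(\varphi^2)-M_I(\varphi^2)|\lesssim B^2\delta^{1-2/L}\lesssim B^2\delta. \tag{9}$$

The next lemma is a variant of the multifilter of [DKS18, D+23].

**Lemma 12.** Let $G$ be a component of weight $w\ge\varepsilon$. Let $Z$ be a known submeasure of the input, of mass $O(w)$, that gives mass at least $w/2$ to the original points of $G$. In polynomial time, with probability $\Omega(1)$, we can find a Gaussian $\Gamma$ that $O(1)$-dominates $G$ and satisfies
$$Z\big(|\ell|\ge\tfrac12\|\ell\|_\Gamma\big)\gtrsim w\qquad\text{for every affine }\ell .$$

*Proof.* Fix a $G$-orthonormal basis of the quadratics. Call an original point of $G$ an *inlier* if each basis function is at most $10\sqrt J$ in absolute value there. This excludes mass at most $w/50$. Normalize $Z$ to mass 1. The inliers then have mass at least a known constant $\alpha>0$. By (8) and (F1), every submeasure $Z_0\le Z$ on the inliers with mass at least $\alpha/2$ satisfies
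$$Z_0(p^2)\asymp\|p\|_G^2\qquad\text{for all quadratics }p. \tag{10}$$

We decrease $Z$ while keeping inlier mass at least $\alpha/2$. Choose a large constant $\lambda$, and then a larger constant $V$. At each step, let $\Gamma$ have the mean and covariance of $Z/Z(1)$. Among quadratics with $\operatorname{Var}_\Gamma p=1$, find one of maximal variance under $Z/Z(1)$. Stop if this variance is at most $V$.

Otherwise, (10) for affine functions gives the hypothesis of (4), so $\operatorname{Var}_Gp\lesssim1$. By (10), the inliers contribute $O(1)$ to $Z((p-G(p))^2)$. Let $t_-\le t_+$ be quantiles of $p$ that cut off mass $\alpha/8$ at each end. There are two cases.

- **$t_+-t_->\lambda$.** Delete $\{p\le t_-\}$ or $\{p\ge t_+\}$, by a fair coin. One of these sets is at distance at least $\lambda/2$ from $G(p)$, and deleting it costs inlier mass $O(\lambda^{-2})$. This case occurs at most $8/\alpha$ times. With probability $\Omega(1)$ all choices are right, and their total cost is at most $\alpha/4$.
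- **$t_+-t_-\le\lambda$.** The interval $[t_-,t_+]$ carries inlier mass at least $\alpha/4$, so $|G(p)-t_-|\le\lambda+O(1)$. The score $s=(p-t_-)^2$ has inlier integral $O(\lambda^2)$ and total integral at least $\alpha V/2$. Multiply the weights by $1-s/\max s$, with the maximum taken over the support. This deletes a point. For large $V$, inliers form at most an $\alpha/4$ fraction of the removed mass.

So the invariant holds and the process stops. On quadratics, $\Gamma$ and $Z/Z(1)$ have equal means. At the end we therefore have $Z(p^2)\lesssim\|p\|_\Gamma^2$ for all quadratics $p$. With (10), this proves domination. Taking $p=\ell^2$ and applying the Paley–Zygmund inequality proves the last assertion. ∎

## 6. Locating components of small weight

**Proposition 13.** There is $\gamma_k$ with the following property. Suppose we know a $k$-mixture $H$ with $\|M-H\|_1\le\delta$, where $\varepsilon L^{\gamma_k}\le\delta\le2$. Let $G$ be any component of $M$ of weight at least $\delta L^{-2k}$. Then a randomized procedure, running in time $\mathrm{poly}(n)\varepsilon^{-O(1)}$, outputs with probability $\varepsilon^{O(1)}$ a Gaussian within total variation distance $1/L$ of $G$.

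We call $G$ the *target*. To *guess* means to choose uniformly from the available options. We analyse a run in which all guesses are right.

The procedure works in rounds. At the start of a round, $M$ and $H$ denote submixtures of the original ones, and $M$ contains the target. We hold an $O(\varepsilon)$-sample $Y$ of $M$, and $\|M-H\|_1\lesssim\delta$. Each round either finds the target or deletes a component of $M$ or $H$. So there are at most $2k$ rounds, and the implied constants stay bounded.

Put $a=4D+4C_3+6$. Each round uses a scale $R$, initially $L^{2k+1}$. It will be raised to a constant power $O(1)$ times. We may thus fix $\gamma_k$ so that $\delta R^{-a}\ge\varepsilon L$ throughout.

### 6.1 Covering the mixture

We maintain at most $2k$ known Gaussians, called *references*. Initially they are the components of $H$. A component is *covered* if some reference $R$-dominates it. We keep two invariants.

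- **(I1)** Every component of $H$ is covered.
- **(I2)** For each reference $\Gamma$ and each affine $\ell$, some component $G'$ of $M$ or $H$ has $\|\ell\|_{G'}\ge\|\ell\|_\Gamma/R$.

**Merging.** Call references $\Gamma,\Gamma'$ *separated* if some quadratic $p$ satisfies
$$\operatorname{Var}_\Gamma p+\operatorname{Var}_{\Gamma'}p=1,\qquad|\Gamma(p)-\Gamma'(p)|\ge R^3.$$
Linear algebra decides this and finds $p$.

If two references are not separated, replace them by the Gaussian $\Gamma^*$ with the mean and covariance of $(\Gamma+\Gamma')/2$. Let $p$ be a quadratic with $\|p\|_{\Gamma^*}=1$. By (4), its variances under $\Gamma$ and $\Gamma'$ are $O(1)$. Its two means have sum $O(1)$ and difference $O(R^3)$. So $\Gamma^*$ $O(R^3)$-dominates both references.

Replace $R$ by $R^5$. Covered components stay covered. Invariant (I2) persists because $\|\ell\|_{\Gamma^*}\le\max(\|\ell\|_\Gamma,\|\ell\|_{\Gamma'})$. Repeat until all pairs are separated.

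**Cells.** The *cell* of $\Gamma$ is the set where $|p-\Gamma(p)|\le R^3/3$ for each of its separating quadratics. Cells are disjoint. By (F1), a Gaussian that is $R$-dominated by $\Gamma$ lies in that cell with probability $1-O(\varepsilon)$.

Let $M_\Gamma$ and $H_\Gamma$ consist of the components $R$-dominated by $\Gamma$. Let $Y_\Gamma$ be the part of $Y$ in the cell. Let $v$ be the total weight of the uncovered components of $M$. Then
$$Y_\Gamma\text{ is an }O(v+\varepsilon)\text{-sample of }M_\Gamma,\qquad\|M_\Gamma-H_\Gamma\|_1\lesssim\delta+v. \tag{11}$$
Guess whether $v\le\delta R^{-a}$. If so, the covering is finished.

**Covering one more component.** Otherwise, guess $v$ within a factor of 2; there are $O(L)$ options. Let $G'$ be the heaviest uncovered component, of weight $w'\ge v/k$. Guess whether some reference $R^{a+4}$-dominates $G'$. If so, replace $R$ by $R^{a+4}$, which covers $G'$.

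If not, apply Lemma 11 in each cell. Take $\Phi$ to be the quadratics with norm $\|\cdot\|_\Gamma$, and $Q(p)=H_\Gamma(p^2)$. By (F1), (9) and (11), we may use
$$B=R^2,\qquad\omega=O(v),\qquad\beta=O(R^{a+4}v).$$
Let $Z_\Gamma$ be the output, and put $Z=Y-\sum_\Gamma Z_\Gamma$. Then $Z$ has mass $O(v)=O(w')$.

For each $\Gamma$ there is a unit $p$ with $\|p\|_{G'}>R^{a+4}$. By (F1) and (8), all but mass $w'/(20k)$ of the original points of $G'$ have $|p|\gtrsim R^{a+4}$. By the bound on $Z_{\rm bad}$, the measure $Z_\Gamma$ gives the points of $G'$ mass at most
$$\frac{w'}{20k}+O(\beta R^{-2a-8})\le\frac{w'}{10k}.$$
So $Z$ gives them mass at least $w'/2$. Lemma 12 now supplies a new reference that covers $G'$.

This reference satisfies (I2). If it did not, (F1) and (8) would give $Y(|\ell|\ge\|\ell\|_\Gamma/2)\lesssim\varepsilon$ for some $\ell$. This contradicts Lemma 12, because $w'\ge\varepsilon L/k$.

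In either case return to merging. In total there are at most $k$ covering steps and $2k$ merges.

At the end, $v\le\delta R^{-a}$. The target has weight at least $\delta/R$, so it is covered. Guess its reference $\Gamma$ and pass to $\Gamma$-coordinates. Write $G=\mathcal N(\mu,\Sigma)$. By (3), every component $\mathcal N(\mu',\Sigma')$ of $M_\Gamma$ or $H_\Gamma$ has $|\mu'|+\|\Sigma'-I\|_F\lesssim R$. The remaining difficulty is that $\Sigma$ may have very small eigenvalues.

### 6.2 Estimation through a window

**Lemma 14.** Suppose we know $\Lambda\succeq0$ and $y$ with $|y|\lesssim R$ and $\mathbb E_G[(x-y)^\top\Lambda(x-y)]\le1$. Put $K=(I+\Lambda)^{1/2}$. With probability $\Omega(1)$ we can compute $\hat\mu,\hat\Sigma$ with
$$|K(\hat\mu-\mu)|+\|K(\hat\Sigma-\Sigma)K\|_F\le R^{-10}.$$

*Proof.* Let $W(x)=\exp(-\frac12(x-y)^\top\Lambda(x-y))$ and $\Gamma_W=\mathcal N(y,K^{-2})$. For each component $G'=\mathcal N(\mu',\Sigma')$ of $M_\Gamma$ or $H_\Gamma$, write $WG'=m'G'_W$, where $m'\le1$ and $G'_W=\mathcal N(\mu'_W,\Sigma'_W)$. We first show that
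$$r_{\Gamma_W}(G'_W)\lesssim R\sqrt{1+\log(1/m')}. \tag{12}$$

For the covariance,
$$K\Sigma'_WK=\big(I+K^{-1}(\Sigma'^{-1}-I)K^{-1}\big)^{-1}.$$
Congruence by the contraction $K^{-1}$ multiplies each ordered eigenvalue by a factor in $(0,1]$, by Ostrowski's theorem. So each eigenvalue of $K\Sigma'_WK$ lies between 1 and the corresponding eigenvalue of $\Sigma'$. Hence $\|K\Sigma'_WK-I\|_F\lesssim R$.

The mean $\mu'_W$ minimizes
$$\psi(x)=(x-\mu')^\top\Sigma'^{-1}(x-\mu')+(x-y)^\top\Lambda(x-y),$$
and $m'=\det(I+\Sigma'\Lambda)^{-1/2}e^{-\min\psi/2}$. So both terms of $\psi(\mu'_W)$ are at most $2\log(1/m')$. This gives $|K(\mu'_W-y)|^2\lesssim R^2(1+\log(1/m'))$ and proves (12).

Now apply Lemma 11 to $Y_\Gamma$, with $\Phi=\{Wp:\deg p\le D\}$ normed by $\|p\|_{\Gamma_W}$, and $Q(\varphi)=H_\Gamma(\varphi^2)$. For unit $p$, (F1), (2) and (12) give
$$G'(|Wp|^L)^{1/L}\lesssim (m')^{1/L}L^{D/2}R^D(1+\log(1/m'))^{D/2}\lesssim(LR)^D.$$
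So we may take $B=R^{2D}$, $\omega=O(\delta R^{-a})$ and, by (9), $\beta=O(B^2\delta)$. By (1), we obtain $F^{\le D}_{WM_\Gamma}$ in $\Gamma_W$-coordinates, with error $O(\delta R^{2D-a/2})$.

By (2) and (12), components with $m'<\varepsilon^2$ contribute $O(\varepsilon R^D)$, which is absorbed in this error. The others have radius at most $R^2$. Jensen's inequality gives $m'\ge1/2$ for the target, so its weight in $WM_\Gamma$ is at least $\delta/(2R)$. By the choice of $a$, Corollary 10 applies with $R^2$ in place of $R$. Guess the right output pair. It gives the parameters $(\mu_W,\Sigma_W)$ of the windowed target to accuracy $R^{-20}$, in the coordinates $K(x-y)$.

It remains to undo the window. In these coordinates its matrix is $\tilde\Lambda=K^{-1}\Lambda K^{-1}\preceq I$. The target has parameters $(\tilde\mu,\tilde\Sigma)$ with $\|\tilde\Sigma\|_{\rm op}\le\|\Sigma\|_{\rm op}+\operatorname{tr}\Lambda\Sigma\lesssim R$. We have
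$$(\tilde\mu,\tilde\Sigma)=(N\mu_W,N\Sigma_W),\qquad N=(I-\Sigma_W\tilde\Lambda)^{-1}=I+\tilde\Sigma\tilde\Lambda .$$
The quantities $\|N\|_{\rm op}$, $\|\Sigma_W\|_{\rm op}$ and $|\mu_W|$ are all $O(R)$. So these formulas amplify Euclidean and Frobenius errors by $O(R^3)$. ∎

### 6.3 Zooming in

Put $\Sigma_s=\Sigma+sI$. For $s=1,\frac12,\frac14,\dots$ we compute estimates with
$$|\Sigma_s^{-1/2}(\hat\mu-\mu)|+\|\Sigma_s^{-1/2}(\hat\Sigma-\Sigma)\Sigma_s^{-1/2}\|_F\le R^{-6}. \tag{13}$$
For $s=1$, use Lemma 14 with $\Lambda=0$ and $y=0$.

Given (13) at scale $2s$, put $y=\hat\mu$ and $S=\hat\Sigma+sI$. Then $\frac12\Sigma_s\preceq S\preceq2\Sigma_s$, $|S^{-1/2}(\mu-y)|\le1$ and $|y|\lesssim R$. Let $\Pi$ project onto the eigenvectors of $S$ with eigenvalue below $1/4$. Its rank is $O(R^2)$, because $\|\Sigma-I\|_F\lesssim R$. Take $\Lambda=R^{-3}S^{-1}\Pi$. Then
$$\mathbb E_G[(x-y)^\top\Lambda(x-y)]\le R^{-3}(2\operatorname{rank}\Pi+1)\le1,\qquad I+\Lambda\succeq\tfrac12R^{-3}\Sigma_s^{-1}.$$
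So Lemma 14 gives (13) at scale $s$.

Stop at the first $s\le\varepsilon^{8k+7}$, after $O(L)$ windows. Guess whether $\Sigma\succeq sI$. If so, output $\mathcal N(\hat\mu,\hat\Sigma)$. By (13) and (F2), it is within $1/L$ of the target.

### 6.4 Cutting along a thin direction

Otherwise, let $u$ be a unit eigenvector of $\hat\Sigma$ with the smallest eigenvalue, and put $\ell(x)=u\cdot(x-\hat\mu)$. By (13), $\|\ell\|_G^2\le16s$, so $\|\ell\|_G\le\varepsilon^{4k+3}$. Also $\|\ell\|_\Gamma\ge1$. By (I2), some component $G'$ of $M$ or $H$ has $\|\ell\|_{G'}\ge1/R\ge\varepsilon$.

There are at most $2k$ components. So for some $1\le j\le2k+1$, none has $\|\ell\|_{G'}\in(\varepsilon^{2j+1},\varepsilon^{2j-1})$. Guess $j$, and restrict $Y$ to the slab $\{|\ell|\le\varepsilon^{2j}\}$.

The narrow components, including the target, lie in the slab with probability at least $1-\varepsilon^2$. The wide ones lie in it with probability $O(\varepsilon)$. Delete the wide components from $M$ and $H$; there is at least one. The new $Y$ is an $O(\varepsilon)$-sample of the new $M$, and still $\|M-H\|_1\lesssim\delta$. Start the next round.

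Altogether we make $O(1)$ guesses with $O(L)$ options each, and $O(L)$ further steps that each succeed with probability $\Omega(1)$. The success probability is therefore $\varepsilon^{O(1)}$. This proves Proposition 13. ∎

## 7. Reducing the error

**Proposition 15.** There is $c_0>0$ with the following property. Let $\delta\le2$ and $\omega=c_0\delta L^{-(2k-1)}$. Suppose we know a $k$-mixture $H$ with $\|H-M\|_1\le\delta$. Suppose we also know Gaussians $G_i^\circ$ with $\mathrm{TV}(G_i^\circ,G_i)\le1/L$ for $i\in I$, where
$$3\varepsilon+\sum_{i\notin I}w_i\le\omega .$$
Then in time $\mathrm{poly}(n)\varepsilon^{-O(1)}$ we can compute, with probability $1-\varepsilon$, a $k$-mixture $H'$ of mass 1 with $\|H'-M\|_1\le\delta/10$.

*Proof.* We will choose a large constant $C_4$, and then $c_0$. Implied constants in the estimates below depend on neither.

**Grouping.** Consider the at most $2k$ known Gaussians: the $G_i^\circ$ and the components of $H$. Their Hellinger distances $\mathsf h$ have a closed form, and $\mathsf h^2\le\mathrm{TV}\le\sqrt2\,\mathsf h$.

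Put $b_0=\frac12$ and $b_{t+1}=b_t^{C_4}$. For some $t\le2k^2$, no pairwise distance lies in $[b_{t+1},b_t)$. With $b=b_t$, the known Gaussians split into groups of diameter below $b^{C_4}$, at mutual distance at least $b$. Choose a representative $\Gamma_j$ of each group, and assign $G_i$ to the group of $G_i^\circ$.

This splits $M_I=\sum M_j$ and $H=\sum H_j$. By (F2), for small $\varepsilon$, every component in group $j$ has $\Gamma_j$-radius at most $\eta=O(b^{C_4/2})$.

For a tuple $p=(p_j)$ of functions put $|p|^2=\sum\|p_j\|_{\Gamma_j}^2$. Let $\lambda=b^{2C_1}$. For polynomials of degree at most $D$, Lemma 8 gives
$$\Big\|\sum_jp_j\Gamma_j\Big\|_1\gtrsim\lambda|p|. \tag{14}$$
Increasing $C_4$ makes $\eta/\lambda^3$ as small as we wish.

Write $M_j-H_j=(P_j+E_j)\Gamma_j$, where $P_j$ is the Hermite projection to degree at most $D$. Lemma 7 gives $|E|\lesssim\eta|P|$. The measure $f=M_I-H$ has $\|f\|_1\le2\delta$, so (14) gives $|P|\lesssim\delta/\lambda$.

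**Estimating $P$.** Put $\bar\Gamma=\sum\Gamma_j$ and $\varphi_p=\sum p_j\Gamma_j/\bar\Gamma$. Then $f=(\varphi_P+\varphi_E)\bar\Gamma$. By Jensen's inequality,
$$\bar\Gamma(|\varphi_p|^q)\le\sum_j\Gamma_j(|p_j|^q)\qquad(q\ge1). \tag{15}$$
Let $\Phi$ consist of the $\varphi_p$ with $\deg p_j\le D$, normed by $|p|$.

By Lemma 7, each component $G'$ in group $j$ has $\|G'/\Gamma_j\|_{\Gamma_j}\lesssim1$. So Cauchy–Schwarz, (15) and (F1) give the moment bound of Lemma 11 with $B\lesssim L^{D/2}=L^{2k-1}$. For unit $p$ they also give
$$|f(\varphi_p^2)|\le(|P|+|E|)\,\bar\Gamma(\varphi_p^4)^{1/2}\lesssim\delta/\lambda .$$
Unlike (9), this bound loses no logarithm.

The input is an $\omega$-sample of $M_I$. Apply Lemma 11 with $Q(\varphi)=H(\varphi^2)$ and $\beta=O(\delta/\lambda+\omega B^2)$. Subtracting $H(\varphi_p)$, we learn the linear functional $p\mapsto f(\varphi_p)$ with error
$$O\big(\sqrt{\omega\delta/\lambda}+\omega B\big)=O\big(\delta\sqrt{c_0/\lambda}\big).$$

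For unit $p$ we have $f(\varphi_p)=\bar\Gamma(\varphi_P\varphi_p)+O(\eta\delta/\lambda)$. By (14) and Cauchy–Schwarz, the Gram form satisfies $\bar\Gamma(\varphi_p^2)\gtrsim\lambda^2|p|^2$. Solving the linear system gives $\widehat P$ with
$$|\widehat P-P|\lesssim\big(\eta\lambda^{-3}+\sqrt{c_0}\,\lambda^{-5/2}\big)\delta .$$
Choose $C_4$ large, and then $c_0$ small. This error is then at most $c_1\delta$, for any prescribed constant $c_1>0$.

The integrals against $H$ and $\bar\Gamma$ used here have integrands of variance $O(1)$. We compute them entrywise to accuracy $\varepsilon^2/J$ by sampling, which has a negligible effect.

**Refitting.** From $H_j$ and $\widehat P_j$ we obtain $F_{M_j}^{\le D}$ in $\Gamma_j$-coordinates, with error $c_1\delta$. We know the number of components of $M_j$. Apply Theorem 4 with this number and $R=\eta_0/C_0$.

The output $H_j'$ has radii at most $\eta_0$, so it is a genuine mixture. By Lemma 7 and (1), $\|H_j'-M_j\|_1\lesssim c_1\delta$. Hence $\sum H_j'$ has at most $k$ components and is within $O(c_1\delta)+\omega$ of $M$. Normalizing its mass at most doubles this error. ∎

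## 8. Proofs of Theorems 1 and 2

We use the minimum-distance estimate [DL01, Theorem 6.3]. Given candidate densities $H_1,\dots,H_m$, it selects the one that best matches the data on the sets $\{H_a>H_b\}$. Its $L^1$ error is at most $3\min_a\|H_a-M\|_1$, plus four times the largest discrepancy between the data and $M$ on these sets.

For $k$-mixtures these sets are covered by (8), so the additive term is $O(\varepsilon)$. The probabilities of the sets under the candidates can be computed to accuracy $\varepsilon$ by sampling.

**The algorithm.** Start with $H^{(0)}=\mathcal N(0,I)$ and an empty list $\mathcal L$. For $t=0,1,\dots$, while $\delta_t=2^{1-t}\ge\varepsilon$, do the following.

1. If $\delta_t\ge\varepsilon L^{\gamma_k}$, run Proposition 13 on $(H^{(t)},\delta_t)$ a total of $\varepsilon^{-C}$ times, for a large constant $C$. Add the outputs to $\mathcal L$.
2. Run Proposition 15 on $(H^{(t)},\delta_t)$ with every tuple of at most $k$ members of $\mathcal L$.
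3. Select $H^{(t+1)}$ from these outputs and $H^{(t)}$.

Finally, select $\widehat M$ from all the $H^{(t)}$. Discard any call that exceeds its time bound or gives an invalid output. The total time is $\mathrm{poly}(n)\varepsilon^{-O(1)}$.

*Proof of Theorem 1.* Put $\delta_*=6c_0^{-1}(\varepsilon+w_{\rm light})L^{2k-1}$. We show that, while $\delta_t\ge\delta_*$, the bound $\|H^{(t)}-M\|_1\le\delta_t$ passes from $t$ to $t+1$ with probability $1-O(\varepsilon)$. It holds at $t=0$.

Let $I$ index the components that are within $1/L$ of a member of $\mathcal L$ after step 1. If $\delta_t\ge\varepsilon L^{\gamma_k}$, the weight outside $I$ is at most $k\delta_tL^{-2k}$. Otherwise, the last execution of step 1 found every component of weight at least $\varepsilon L^{\gamma_k}$, so the weight outside $I$ is at most $w_{\rm light}$.

In both cases Proposition 15 applies to one of the tuples. Therefore
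$$\|H^{(t+1)}-M\|_1\le\tfrac3{10}\delta_t+O(\varepsilon)\le\delta_{t+1}.$$
There are $O(L)$ iterations. So with probability $0.99$, including the event (8), some $H^{(t)}$ has error at most $\delta_*$ and $\widehat M$ has error $O(\delta_*)$. ∎

*Proof of Theorem 2.* Theorem 1 remains true if $\gamma_k$ is increased, so we may take $\gamma_k$ large. Here $w_{\rm light}=0$, so $\Delta:=\|M-\widehat M\|_1\lesssim\varepsilon L^{2k-1}$.

Let $\kappa=b^{C'}$ for a large constant $C'$. For large $\gamma_k$ we have $\Delta<w_i\kappa^{C_2}$. By Corollary 9, each $G_i$ has a component $\widehat G_i$ within distance $\kappa$. Since $\kappa\le b/4$, these components are distinct and exhaust $\widehat M$.

Fix $i$ and put $f=w_iG_i-\hat w_i\widehat G_i$. By (F2) and Lemma 7, $f=(P+E)G_i$ with $\deg P\le D$ and $\|E\|_{G_i}\lesssim\sqrt\kappa\,\|P\|_{G_i}$. All other components of both mixtures are at distance at least $b/2$ from $G_i$. Lemma 8 gives
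$$\Delta\ge\big((b/2)^{C_1}-O(\sqrt\kappa)\big)\|P\|_{G_i}.$$
Hence $\|f\|_1\lesssim b^{-C_1}\Delta$. Finally, $|w_i-\hat w_i|\le\|f\|_1$ and $w_i\|G_i-\widehat G_i\|_1\le2\|f\|_1$. ∎

## 9. Proof of Theorem 3

We use the moment-matching method of [DKS17], which treats $k=1$. For a distribution $A$ on $\mathbb R$ and a unit vector $v$, let $A_v$ have law $A$ along $v$ and be an independent standard Gaussian on $v^\perp$.

The generic bound of [DKS17, Proposition 3.3] is as follows. Suppose that $A$ matches the first $m$ moments of $\Gamma=\mathcal N(0,1)$, that $\chi^2(A,\Gamma)=O(1)$, and that $\mathrm{TV}(A_v,A_{v'})>2\rho$ whenever $|v\cdot v'|\le1/8$. Then, for large $d$, learning $A_v$ to error $\rho$ requires $2^{d^{\Omega(1)}}$ statistical queries or tolerance $d^{-\Omega(m)}$.

**The mixture.** Let $\zeta$ be the $k$-point Gauss–Hermite quadrature variable. It satisfies $\mathbb E\,\mathrm{He}_j(\zeta)=0$ for $1\le j<2k$, and $\mathbb E\,\mathrm{He}_{2k}(\zeta)=-k!$. Define $s$ by $s^{2k}=c'\varepsilon L^k$, where $c'=c'(k,m)$ is small. Let $M$ be the law of $s\zeta+\sqrt{1-s^2}\,Z$, with $Z\sim\Gamma$ independent of $\zeta$.

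This is a $k$-mixture whose weights depend only on $k$. Since $M(\mathrm{He}_j)=s^j\,\mathbb E\,\mathrm{He}_j(\zeta)$,
$$M/\Gamma=1-\frac{k!}{(2k)!}s^{2k}\mathrm{He}_{2k}+O_{L^2(\Gamma)}(s^{2k+1}).$$
For $|v\cdot v'|\le1/8$, the polynomial $\mathrm{He}_{2k}(v\cdot x)-\mathrm{He}_{2k}(v'\cdot x)$ has $L^2$ norm $\Omega(1)$. By (F1) its $L^1$ norm is also $\Omega(1)$. So $\mathrm{TV}(M_v,M_{v'})\gtrsim s^{2k}$.

**The corruption.** The moment differences $\Delta_j=M(x^j)-\Gamma(x^j)$ vanish for $j<2k$ and are $O_{k,m}(s^{2k})$ for $j\le m$. Put $T=\sqrt L$. Let $P$ be the polynomial of degree at most $m$ with
$$\int_{-1}^1P(u)u^j\,du=\Delta_jT^{-j}\qquad(0\le j\le m).$$
The right sides are $O_{k,m}(c'\varepsilon)$. So $|P|\le\varepsilon$ on $[-1,1]$ for small $c'$. Define
$$A(x)=M(x)-T^{-1}P(x/T)\,1_{|x|\le T}.$$
For small $\varepsilon$ we have $M(x)\ge\varepsilon^{0.6}$ on $[-T,T]$, so $A$ is a probability density. It matches $m$ moments of $\Gamma$, and it has $\chi^2(A,\Gamma)=O(1)$ and $\mathrm{TV}(A,M)\le\varepsilon$.

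Thus $A_v$ is an admissible corruption of $M_v$. Since $s^{2k}\gg\varepsilon$, we also have $\mathrm{TV}(A_v,A_{v'})\gtrsim s^{2k}$. Learning $M_v$ to within a small multiple of $s^{2k}$ would learn $A_v$ to within a small multiple of $s^{2k}$, so the generic bound applies. ∎
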